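\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,fullpage,hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lema}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\re}{Re}
\newcommand{\Gt}{\mathrm{G}_2}
\newcommand{\Sp}{\mathrm{Spin}(7)}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\sy}{\mathsf{s}}
\newcommand{\eps}{\varepsilon}

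\begin{document}
\title{Einstein metrics and Killing spinors on open manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every open manifold of dimension at least four carries a Ricci-flat metric, and an Einstein metric with any other prescribed constant; these metrics need not be complete. We also show that each $\Gt$ structure on an open $7$-manifold is homotopic to one given by a Killing spinor, whose cone has holonomy $\Sp$. On a closed manifold, both kinds of solution become uniformly dense once a totally disconnected singular set of measure zero is allowed.
\end{abstract}

\maketitle

\section{Introduction}

Spinorial equations are among the main sources of Einstein metrics. A metric with a parallel spinor is Ricci-flat, and a metric with a real Killing spinor is Einstein with positive constant. In dimensions $7$ and $8$ a parallel spinor leads to the holonomy groups $\Gt$ and $\Sp$. Metrics with these holonomies were found on balls by Bryant \cite{Br87}, on certain vector bundles by Bryant and Salamon \cite{BS}, and on certain closed manifolds by Joyce \cite{Jo}.

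A unit spinor in dimension $7$ gives a $\Gt$ structure, that is, a positive $3$-form $\varphi$, and a unit positive spinor in dimension $8$ gives a $\Sp$ structure. Their torsion classes were expressed through the spinor in \cite{ACFH} and by Mart\'in-Merch\'an in \cite{MM}, where the two geometries are also compared on hypersurfaces, circle bundles and warped products. Killing spinors correspond to \emph{nearly parallel} $\Gt$ structures, those with $d\varphi=\lambda *\varphi$ for a constant $\lambda\neq 0$ \cite{FKMS}. After scaling to $\lambda=4$, the cone over such a structure has a parallel $\Sp$ structure \cite{Ba}, and the product with a circle has a locally conformally parallel one.

These descriptions do not tell which manifolds carry a solution, and the same question arises for the Einstein equation itself. For closed manifolds there are obstructions, such as the theorem of Myers and the Hitchin--Thorpe inequality \cite{Be}. On an open manifold, Gromov's $h$-principle \cite{Gr,EM} solves invariant curvature \emph{inequalities}. It does not apply to the Einstein equation: solutions are real analytic, so they cannot be modified in one place and kept in another.

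Some special cases are classical. A parallelizable open $n$-manifold immerses in $\R^n$ \cite{Hir}, and so it has metrics of constant curvature; no other simply connected open manifold does. The Cauchy--Kovalevskaya theorem produces solutions near an analytic hypersurface on which the constraint equations hold \cite{Br10,CLSS,Hit}. In this way Crowley and Nordstr\"om \cite{CN} deduced from their $h$-principle for coclosed $\Gt$ structures that the product of any closed spin $7$-manifold with an interval has a parallel $\Sp$ structure. For a compact manifold with boundary and $\pi_1(M,\partial M)=0$, Anderson \cite{An} proved that the moduli space of Einstein metrics is an infinite dimensional manifold provided that it is not empty; see also \cite{AH}.

Our first result says that the topology of an open manifold never obstructs the Einstein equation. Manifolds are smooth and connected, and \emph{open} means non-compact and without boundary.

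\begin{theo}\label{einstein}
Let $M$ be an open manifold of dimension $n\geq 4$ and let $\lambda\in\R$. Then $M$ has a smooth Riemannian metric with $\Ric=\lambda g$. The metric can be chosen without local Killing fields and, if $\lambda=0$, with restricted holonomy group $\mathrm{SO}(n)$.
\end{theo}

The manifold need not be orientable or of finite type. Completeness cannot be added when $\lambda\geq0$, by the theorems of Myers and Cheeger--Gromoll. The same proof applies to Killing spinors in dimension $7$.

\begin{theo}\label{killing}
Every $\Gt$ structure on an open $7$-manifold is homotopic to a $\Gt$ structure with $d\varphi=4*\varphi$ whose cone has holonomy exactly $\Sp$. In particular, every open spin $7$-manifold has a metric with a real Killing spinor.
\end{theo}

We obtain no smooth solutions on closed manifolds. However, all the obstructions can be confined to a set of topological dimension zero, while the metric stays continuous and is almost arbitrary.

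\begin{theo}\label{dense}
Let $M$ be a closed manifold of dimension $n\geq4$ and let $\eps>0$.
\begin{enumerate}
\item[1.] For every metric $g$ and every $\lambda\in\R$ there are a continuous metric $g'$ with $|g'-g|_g<\eps$ and a compact totally disconnected set $Z$ of measure zero, such that $g'$ is smooth and $\Ric(g')=\lambda g'$ on $M\setminus Z$.
\item[2.] If $n=7$, for every $\Gt$ structure $\varphi$ and every $\lambda\neq0$ there are a continuous $\Gt$ structure $\varphi'$ with $|\varphi'-\varphi|_\varphi<\eps$ and a set $Z$ of the same kind, such that $\varphi'$ is smooth and $d\varphi'=\lambda*\varphi'$ on $M\setminus Z$.
\end{enumerate}
\end{theo}

This may be compared with Lohkamp's density theorem for negative Ricci curvature \cite{Lo}, and contrasted with the removability of metrically small singular sets of Einstein metrics \cite{AS}.

The three theorems follow from Proposition \ref{ext}, which extends a solution, approximately, from a compact set to its union with a closed hypersurface. There are two steps. First we solve the constraint equations on the hypersurface. Their linearization at flat space has a finite dimensional cokernel, and we show that the quadratic terms reach every element of it. Then we prove a theorem of Mergelyan type, which turns a solution of infinite order along the hypersurface into a true solution near it.

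Several ideas are borrowed. Alternating approximation with handle attachment is a standard scheme in complex analysis \cite{Fo}. The role of Killing fields and of second order charges goes back to \cite{FMM}, and localized deformations of the constraints to \cite{CD,CS}. Czimek and Rodnianski \cite{CR} and Mao, Oh and Tao \cite{MOT} used quadratic terms to overcome the cokernel in general relativity. There the energy has a sign, whereas in our Riemannian setting it has none. The kernel in Lemma \ref{div} is of the type used in \cite{MT}, and the covering argument in Proposition \ref{formal} resembles that of \cite{Lo}.

The paper has the following plan. Section \ref{pre} puts the two equations in a common form. Section \ref{con} solves the constraints, and section \ref{app} proves the approximation theorem. Section \ref{sext} constructs local solutions without symmetries and proves the extension result. Section \ref{main} contains the proofs of the main theorems and some examples.

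\section{Preliminaries}\label{pre}

In this section we fix the notation and record the properties shared by the two equations.

\subsection{Structures and solutions.}
We treat two cases at once.
\begin{enumerate}
\item[(E)] Here $n\geq4$ and $\lambda\in\R$. A \emph{structure} is a metric $g$, and it is a \emph{solution} if $\Ric=\lambda g$. We put $\g=\mathfrak{so}(n)$ and $m=2$.
\item[(G)] Here $n=7$ and $\lambda\neq0$. A \emph{structure} is a positive $3$-form $\varphi$, with metric $g$, and it is a \emph{solution} if $d\varphi=\lambda*\varphi$. We put $\g=\g_2$ and $m=1$.
\end{enumerate}
Structures are denoted by $u$, and $|u'-u|$ is the pointwise norm of $g'-g$ or $\varphi'-\varphi$ in the metric of $u$.

In case (G) we identify $\varphi$ with the pair $u=(\varphi,\psi)$ determined by
\begin{equation}\label{pair}
d\varphi=\lambda\psi,\qquad d\psi=0 .
\end{equation}
Such pairs also make sense for $\lambda=0$. This lets us include the flat pair $(\varphi_0,*\varphi_0)$ on $\R^7$, which appears as a limit of rescalings. We vary $u$ to $u+\dd_\lambda w$, where
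\[
\text{(E)}\quad \dd_\lambda w=w\in\Gamma(S^2T^*M),\qquad\qquad
\text{(G)}\quad \dd_\lambda(\alpha,\beta)=(d\alpha+\lambda\beta,\,d\beta),\quad(\alpha,\beta)\in\Omega^2\oplus\Omega^3 .
\]
This preserves (\ref{pair}). Solutions are the zeros of
\[
\text{(E)}\quad P(u)=\Ric-\tfrac12\Scal\, g+\tfrac{n-2}{2}\lambda g,\qquad\qquad \text{(G)}\quad P(u)=\psi-*_\varphi\varphi .
\]
The operator $w\mapsto P(u+\dd_\lambda w)$ has order $m$, and $P'$ denotes its linearization at $0$. In case (G), by \cite[Proposition 10.3.5]{Jo},
\[
P'(\alpha,\beta)=d\beta-*J(d\alpha+\lambda\beta),\qquad J=\tfrac43\pi_1+\pi_7-\pi_{27}.
\]

\subsection{The Bianchi identity.}
For a vector field $X$ put $Q_u^*X=\Lie_Xg$ in case (E) and $Q_u^*X=*\Lie_X\varphi$ in case (G). Let $Q=Q_u$ be the formal adjoint. We write $\sy_\xi$ for the principal symbol at a covector $\xi$, obtained by replacing $\partial$ with $\xi$.

\begin{lema}\label{bianchi}
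For every $u$ the following hold.
\begin{enumerate}
\item[1.] $Q_uP(u)=0$.
\item[2.] The coefficients of $QP'$ vanish to infinite order wherever $P(u)$ does.
\item[3.] If $\xi\neq0$, then $\sy_\xi(Q)$ is onto and its kernel is the image of $\sy_\xi(P')$.
\end{enumerate}
\end{lema}
\begin{proof}
In case (E) the first claim is the contracted Bianchi identity. In case (G), let $X$ have compact support. Then $\int\Lie_X\varphi\wedge*\varphi=3\int\Lie_X\vol_g=0$. Since $i(X)\psi\wedge\psi=\frac12i(X)(\psi\wedge\psi)=0$, we also have
\[
\int\Lie_X\varphi\wedge\psi=\int d(i(X)\varphi)\wedge\psi+\lambda\int i(X)\psi\wedge\psi=0 .
\]
The second claim follows by linearizing the first.

The symbol of $Q^*$ is injective, so that of $Q$ is onto. Let $|\xi|=1$. In case (E) we have $\sy_\xi(P')h=-\frac12(h^\perp-(\tr h^\perp)g^\perp)$, where $\perp$ denotes restriction to $\xi^\perp$. Its image is $S^2(\xi^\perp)=\ker\sy_\xi(Q)$.

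In case (G), the orthogonal complement of the image of $\sy_\xi(P')$ consists of the forms $*(\xi\wedge\gamma)$ with $\gamma\in\Lambda^2\xi^\perp$ and $i(\xi)J(\xi\wedge\gamma)=0$. These $\gamma$ form an $\SU(3)$ submodule of $\Lambda^2_1\oplus\Lambda^2_6\oplus\Lambda^2_8$. It does not contain $\Lambda^2_8$, because $\xi\wedge\Lambda^2_8\subset\Lambda^3_{27}$. Hence the complement has dimension at most $7$. It contains the image of $\sy_\xi(Q^*)$, by the second claim applied to the flat pair, and so the two are equal.
\end{proof}

In particular, $QQ^*$ and $\Delta=P'P'^*+(Q^*Q)^m$ are elliptic.

\subsection{Killing fields.}\label{skill}
In both cases there is a bundle map $\mu$ with $\Lie_Yg=\mu(Q^*Y)$. Recall that $\nabla^2Y$ is a linear expression in $\nabla\Lie_Yg$ and $\Rm\otimes Y$. Therefore, if $Q^*Y=k$, the pair $(Y,\nabla Y)$ satisfies along every curve an inhomogeneous linear ordinary differential equation whose coefficients are built from $u$ and $k$. We call it the \emph{transport equation}.

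The metric of a solution is Einstein, so it is analytic in harmonic coordinates \cite{DK}. In case (G) so is $\varphi$, being an eigenform of the Laplacian.

\begin{defi}
A solution is \emph{asymmetric} if it has no non-zero Killing field on any open subset of its domain.
\end{defi}

By Nomizu \cite{No}, local Killing fields of an analytic metric continue along every path. Moreover, their germs at $x$ correspond to the elements $(Y(x),\nabla Y(x))\in T_xM\oplus\mathfrak{so}(T_xM)$ which satisfy the linear equations $(\Lie_Y\nabla^j\Rm)(x)=0$ for all $j$. So a solution on a connected set is asymmetric if and only if finitely many of these equations, at any one point, have only the zero solution. This is an open condition on a finite jet of $u$ at that point.

\section{The constraint equations}\label{con}

Let $S\subset M$ be a closed two-sided hypersurface, with signed distance $t$. Our aim is to make $P(u)$ vanish to infinite order on $S$.

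\subsection{Cauchy data.}
In case (E) write $g=dt^2+\gamma_t$. The \emph{Cauchy data} are $z=(\gamma,\kappa)=(\gamma_0,\frac12\partial_t\gamma_t|_{t=0})$, and we put
\[
\Phi(z)=\big(\Scal_\gamma+|\kappa|^2-(\tr\kappa)^2,\ \dv\kappa-d\tr\kappa\big).
\]
By the Gauss and Codazzi equations, $\sy_{dt}(Q)P(u)=0$ on $S$ if and only if $\Phi(z)=((n-2)\lambda,0)$. The flat data on $\R^{n-1}$ are $z_0=(g_{\rm eucl},0)$.

In case (G) the Cauchy data $z=(\rho,\sigma)$ are the pullbacks of $(\varphi,\psi)$ to $S$. The flat data on $\R^6$ are $z_0=(\rho_0,\frac12\omega_0^2)$, where
\[
\omega_0=e^{12}+e^{34}+e^{56},\qquad \rho_0+i\hat\rho_0=(e^1+ie^2)\wedge(e^3+ie^4)\wedge(e^5+ie^6).
\]
Both forms are stable \cite{Hit}. Thus a pair near $z_0$ determines a decomposable complex form $\rho+i\hat\rho$ and a $2$-form $\omega$ near $\omega_0$ with $\sigma=\frac12\omega^2$. With $\vol(\rho)=\frac14\rho\wedge\hat\rho$ and $\vol(\sigma)=\frac16\omega^3$, we put
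\[
\Phi(z)=\big(\vol(\rho)-\vol(\sigma),\ X\mapsto i(X)\rho\wedge\sigma\big).
\]
The second component vanishes exactly when $\rho\wedge\omega=0$. Hence $\Phi(z)=0$ says that $z$ is an $\SU(3)$ structure.

In both cases the data are varied to $z+\dd_\lambda v$, with the same formulas as before; in case (E), $v=(h,k)$ is a pair of symmetric tensors. On $\R^{n-1}$ we regard $\Phi$ as a function with values in $\R^n=\R\oplus\R^{n-1}$, and expand
\[
\Phi(z_0+\dd_0v)=Lv+\Phi_2(v)+\dots
\]
with $L$ linear and $\Phi_2$ quadratic.

Fix an integer $s>n+2$ and let $\B\subset\R^{n-1}$ be the closed unit ball. In this section values of $\Phi$ are measured in $H^s$. In case (E), $z$ and $v$ are measured in $H^{s+2}\times H^{s+1}$. In case (G), $z$ is measured in $H^s$ and $v$ in $H^{s+1}$. All these norms are taken on $2\B$ and written $\|\cdot\|$. With them, $\Phi$ is a smooth map near $z_0$.

\subsection{The linear and quadratic terms.}
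Let $\kk$ be the kernel of the formal adjoint $L^*$.

\begin{lema}\label{inverse}
The space $\kk$ consists of affine maps $\R^{n-1}\to\R^n$. There is a bounded linear operator $\mathcal R$ which sends each $f$ supported in $\B$ and $L^2$-orthogonal to $\kk$ to a solution of $L\mathcal Rf=f$ supported in $\B$. The derivatives of $\mathcal Rf$ which occur in $\Phi$ are given by pseudodifferential operators of order at most $0$ applied to $f$.
\end{lema}
\begin{proof}
Write $Y=(N,X)$. We claim that
\begin{equation}\label{hess}
\partial_i\partial_jY=M_{ij}L^*Y,
\end{equation}
where the $M_{ij}$ have constant coefficients and order $1$, except that in case (E) they have order $0$ on the component dual to $h$.

In case (E), the components of $L^*Y$ are $\nabla^2N$ and $\sym\nabla X$, up to invertible algebraic maps. The claim follows because $\nabla^2X$ is a linear function of $\nabla\sym\nabla X$.

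In case (G), the variations of the two volumes are $\frac12\dot\rho\wedge\hat\rho_0$ and $\frac12\omega_0\wedge\dot\sigma$. Integrating by parts, the components of $L^*Y$ are, up to signs and Hodge stars,
\[
\Lie_X\rho_0-\tfrac12dN\wedge\omega_0,\qquad \Lie_X(\tfrac12\omega_0^2)+\tfrac12dN\wedge\hat\rho_0 .
\]
The annihilator of $z_0$ in $\mathfrak{gl}(6,\R)$ is $\mathfrak{su}(3)$. The terms with $dN$ lie in copies of the $\SU(3)$ module $\R^6$, which does not occur in $S^2\R^6=\mathbf 1\oplus\mathbf 8\oplus\mathbf{12}$. Hence $\sym\nabla X$ is a linear function of $L^*Y$, and this gives (\ref{hess}) for $X$. The first form expresses $dN$ through $L^*Y$ and $\nabla X$, and one more derivative gives (\ref{hess}) for $N$.

By (\ref{hess}), the elements of $\kk$ are affine and $\partial_i\partial_jF=LM_{ij}^*F$ for all $F$. We now use the Bogovski\u{\i} operator. It is pseudodifferential of order $-1$, preserves the condition of being supported in $\B$, and inverts the divergence on functions of integral zero \cite[Section 3]{CM}. If $f$ is orthogonal to all affine maps, two applications give $f=\sum\partial_i\partial_jF_{ij}$, and we put $\mathcal Rf=\sum M_{ij}^*F_{ij}$.

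Finally, as $v$ ranges over the smooth variations supported in the interior of $\B$, the functionals $\langle Lv,\cdot\rangle$ on the space of affine maps fill the annihilator of $\kk$. So a smooth correction of finite rank reduces the general case to the previous one.
\end{proof}

For a compactly supported $v$, define $q(v)\in\kk^*$ by $q(v)(Y)=\int\langle\Phi_2(v),Y\rangle$. The next lemma is the source of the flexibility.

\begin{lema}\label{waves}
There are smooth $v_1,\dots,v_N\in\ker L$, with disjoint supports in the interior of $\B$, such that $0$ is an interior point of the convex hull of $q(v_1),\dots,q(v_N)$.
\end{lema}
\begin{proof}
We begin with plane waves which depend on $a,b\in\R$ and on a frequency $\tau$.

In case (E), since $n\geq4$, there is a trace-free symmetric tensor $\varpi$ on $\R^{n-1}$ with $|\varpi|=1$ and $\varpi(e_1,\cdot)=0$. Take
\[
h=2a\tau^{-1}\sin(\tau x_1)\varpi,\qquad k=b\cos(\tau x_1)\varpi .
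\]
Let $\gamma=g_{\rm eucl}+h$ and $H=\frac12\gamma^{-1}\partial_1\gamma$. Then $\Scal_\gamma=-2\partial_1\tr H-(\tr H)^2-|H|^2$ and $\dv k=-\langle H,k\rangle e^1$. So the mean of $\Phi_2$ over a period is $\frac12(b^2-a^2,\,-ab\,e^1)$.

In case (G), let $\varpi=e^{34}-e^{56}$. We have
\begin{equation}\label{exact}
\Phi\big(z_0+(a\,e^1\wedge\varpi,\ b\,e^{12}\wedge\varpi)\big)=\big(\sqrt{1-a^2}-\sqrt{1-b^2},\ -2ab\,e^1\big).
\end{equation}
Indeed, $\rho=e^1\wedge(e^{35}-e^{46}+a\varpi)-e^2\wedge(e^{36}+e^{45})$. The two $2$-forms in parentheses have zero product and squares $2(1-a^2)e^{3456}$ and $2e^{3456}$, which gives $\vol(\rho)$. Also $\omega=c\,e^{12}+c^{-1}(e^{34}+e^{56}+b\varpi)$ with $c=\sqrt{1-b^2}$, which gives $\vol(\sigma)$. In $i(X)\rho\wedge\sigma$ only the term with $\varpi\wedge\varpi$ survives. Now take
\[
(\alpha,\beta)=\tau^{-1}\sin(\tau x_1)\,(a\varpi,\ b\,e^2\wedge\varpi).
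\]
By (\ref{exact}) this lies in $\ker L$, and the mean of $\Phi_2$ is $(\frac14(b^2-a^2),\,-ab\,e^1)$.

In both cases the means fill the plane $\R\oplus\R e^1$. Rotating by $\mathrm{SO}(n-1)$ or $\SU(3)$, they fill $\R^n$.

Next we localize. Let $\mathcal A$ be $L$ in case (G). In case (E) let it be the divergence, acting on pairs of trace-free tensors. Then $\ker\mathcal A\subset\ker L$ contains our waves. The operator $\mathcal A$ is homogeneous of order one and equivariant under a group which is transitive on the unit sphere. So the non-zero eigenvalues of $\sy_\xi(\mathcal A)^*\sy_\xi(\mathcal A)$ are $c_i|\xi|^2$ for some constants $c_i$. The homogeneous polynomial
\[
\pi(\xi)=\prod_i\big(|\xi|^2-c_i^{-1}\sy_\xi(\mathcal A)^*\sy_\xi(\mathcal A)\big)
\]
is the orthogonal projection onto $\ker\sy_\xi(\mathcal A)$ when $|\xi|=1$. Let $v$ be one of the waves and take $\chi\in C_c^\infty$ with $\int\chi^2=1$. Then $\tilde v=\tau^{-\deg\pi}\pi(-i\partial)(\chi v)$ has compact support and lies in $\ker L$. Each derivative of $\tilde v$ agrees with $\chi$ times the same derivative of $v$, up to terms of lower order in $\tau$. All the monomials of $\Phi_2(v)$ are bounded as $\tau\to\infty$, so $\int\Phi_2(\tilde v)$ tends to the mean computed above. Thus the vectors $\int\Phi_2(v)$, with $v\in\ker L$ smooth and compactly supported, are dense in $\R^n$.

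Such a $v$ can be translated, dilated and multiplied by a constant so that $\Phi_2(v)$ becomes $r^{1-n}\Phi_2(v)((x-x_0)/r)$. In case (E) the dilation is $(h(x/r),r^{-1}k(x/r))$. Letting $r\to0$, we see that every functional $Y\mapsto\langle c,Y(x_0)\rangle$, with $c\in\R^n$, is a limit of elements $q(v)$ with $v$ supported arbitrarily near $x_0$. Finitely many of these functionals, with $x_0$ interior to $\B$, have $0$ in the interior of their convex hull. This is an open condition, so we may take the points distinct and then approximate.
\end{proof}

\subsection{Solving the constraints.}
We can now change $\Phi$ by any small function, with no orthogonality condition.

\begin{lema}\label{local}
For every $\eps>0$ there is $\delta(\eps)\in(0,\eps)$ with the following property. Let $z$ be smooth data on $2\B$, let $f$ be smooth and supported in $\B$, and let $\nu\in\R$. Suppose that $\|z-z_0\|$, $\|f\|$ and $|\nu|$ are less than $\delta(\eps)$. Then there is a smooth $v$ supported in $\B$ with $\|v\|<\eps$ and
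\[
\Phi(z+\dd_\nu v)=\Phi(z)+f .
\]
\end{lema}
\begin{proof}
Among the $H^s$ functions supported in $\B$, choose a projection $\Pi$ with kernel $\kk^\perp$ whose range consists of smooth functions. Identify the range with $\kk^*$. We look for
\[
v=\sum c_jv_j+\mathcal Ry,\qquad c\in\R^N,\quad y\in\kk^\perp .
\]
Let $E=\Phi(z+\dd_\nu v)-\Phi(z)-f$. By the implicit function theorem, the equation $(1-\Pi)E=0$ defines a smooth map $y=y(z,f,\nu,c)$ near $(z_0,0,0,0)$, and $y(z_0,0,0,c)=O(|c|^2)$. It remains to solve the finite dimensional equation $b(z,f,\nu,c)=0$, where $b=\Pi E$. Since the supports of the $v_j$ are disjoint,
\[
b(z_0,0,0,c)=\sum c_j^2\,q(v_j)+O(|c|^3).
\]
By Lemma \ref{waves}, the quadratic part has a zero with all $c_j>0$, and its differential there is onto. The maps $c\mapsto\tau^{-2}b(z_0,0,0,\tau c)$ converge to the quadratic part in $C^1$ as $\tau\to0$. Hence $b(z_0,0,0,\cdot)$ has arbitrarily small zeros at which it is a submersion. Each of them persists when $(z,f,\nu)$ is close enough to $(z_0,0,0)$. This gives an arbitrarily small solution $v$.

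To see that $v$ is smooth, note that $Lv=y$. So the equation $E=0$ reads $y=f-\mathcal N(x,Ty)$. Here $T$ is a fixed matrix of pseudodifferential operators of order $0$, and $\mathcal N$ is the smooth function which expresses $\Phi(z+\dd_\nu v)-\Phi(z)-Lv$. If $\eps$ is small, the derivative of $\mathcal N$ in its second variable is bounded by $(2\|T\|_{L^2\to L^2})^{-1}$ on the relevant range. Suppose that $y\in H^\ell$ with $\ell\geq s$, and let $D$ be a difference quotient. Commutators of $T$ with derivatives and with $D$ have order $0$, uniformly in the step. The product rule then gives
\[
\|\nabla^\ell Dy\|_{L^2}\leq\tfrac12\|\nabla^\ell Dy\|_{L^2}+C,
\]
with $C$ independent of the step. Thus $y\in H^{\ell+1}$, and $y$ is smooth by induction.
\end{proof}

\begin{prop}\label{formal}
For every $\eps>0$ there is $\eps_0>0$ with the following property. Let $u$ be a structure on $M$ which is a solution near a compact set $A$. In case (G) assume that $|P(u)|<\eps_0$ along $S$. Then there is a structure $u'$, equal to $u$ near $A$ and outside a compact set, such that $|u'-u|<\eps$ and $P(u')$ vanishes to infinite order on $S$.
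\end{prop}
\begin{proof}
\emph{The constraints.} Let $z$ be the data of $u$. Put $f=((n-2)\lambda,0)-\Phi(z)$ in case (E) and $f=-\Phi(z)$ in case (G). Then $f$ vanishes near $A\cap S$.

For small $r$, take a maximal $r/2$-separated set $\{x_a\}$ in $S$. The closed balls $B(x_a,r)$ fall into $N_0$ families of disjoint balls, with $N_0$ depending only on $n$. On $B(x_a,2r)$ use normal coordinates divided by $r$. In case (G), base them on a frame adapted to the $\SU(3)$ structure induced by $\varphi$. Rescale the data to $(r^{-2}\gamma,r^{-1}\kappa)$ or $(r^{-3}\rho,r^{-4}\sigma)$. This multiplies the components of $\Phi$ by constants and turns $\dd_\lambda$ into $\dd_{r\lambda}$.

Choose a partition of unity $\{\chi_a\}$ subordinate to the balls $B(x_a,r)$. For small $r$, the derivatives of the $\chi_a$ and of the transition maps, up to any fixed order, can be bounded in the rescaled charts by universal constants. As $r\to0$, the rescaled norms of $z-z_0$ and $\chi_af$ tend to $0$ in case (E), and become at most $C\eps_0$ in case (G). Both statements are uniform in $a$.

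Treat the families one after another. In each ball of the current family where $\chi_af\not\equiv0$, use Lemma \ref{local} to add $\chi_af$ to $\Phi$. If the data are within $\delta(\eps')$ of $z_0$ in every chart before a step, they are within $C\eps'$ after it, with $C$ universal. So we choose $\eps_{N_0}$ small, put $\eps_{j-1}=\delta(\eps_j)/C$ for $j=N_0,\dots,2$, and then take $\eps_0$ and $r$ small enough for the first step. All the steps can then be carried out.

We obtain $z'=z+\dd_\lambda v$ with $\Phi(z')=\Phi(z)+f$. For small $r$, the variation $v$ vanishes near $A\cap S$. The pointwise norms of $\gamma'-\gamma$ in case (E), and of $z'-z$ in case (G), are invariant under the rescaling. Hence they are as small as we wish.

\emph{The structure along $S$.} In case (E), replace $\gamma_t$ by $\gamma_t+(\gamma'-\gamma)+2t(\kappa'-\kappa)$ for small $t$. Then $\sy_{dt}(Q)P=0$ on $S$. Adding $\frac12t^2w_0$ to the metric changes $P|_S$ by exactly $\sy_{dt}(P')w_0$. So by Lemma \ref{bianchi} we can achieve $P=0$ on $S$.

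In case (G), $z'$ is an $\SU(3)$ structure close to the one induced by $\varphi$. It is the pullback of the latter by $\exp(b)$, for a unique small endomorphism $b$ of $TS$ orthogonal to $\mathfrak{su}(3)$. Extend $b$ by zero on the normal line and put $\hat u=\exp(b)^*(\varphi,*\varphi)$ along $S$. Extend $v$ independently of $t$. The difference $\hat u-(u+\dd_\lambda v)$ pulls back to zero on $S$, so it equals $dt\wedge w_0$ for a pair $w_0$ of forms on $S$. Then $u+\dd_\lambda(v+tw_0)$ equals $\hat u$ along $S$, and again $P=0$ on $S$.

\emph{Higher orders.} Suppose that $P=t^jF+O(t^{j+1})$ with $j\geq1$. The Bianchi identity gives $\sy_{dt}(Q)F=0$. Let $w_j$ be the solution of least norm of $\sy_{dt}(P')w_j=-F$. Adding $\dd_\lambda\big(\frac{j!}{(j+m)!}t^{j+m}w_j\big)$ makes $P=O(t^{j+1})$, and does not change the structure along $S$. All the $w_j$ vanish on one neighbourhood of $A\cap S$. By Borel's lemma we get a smooth structure near $S$ for which $P$ vanishes to infinite order on $S$. It is close to $u$ along $S$, so we can join it to $u$ with a cut-off function in a thin tubular neighbourhood.
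\end{proof}

\section{Approximation by solutions}\label{app}

This section is devoted to the following result.

\begin{prop}\label{merg}
Let $A\neq M$ be a compact domain with smooth boundary, possibly disconnected. Let $S$ be a closed connected two-sided hypersurface which meets $A$ and is transverse to $\partial A$, and put $K=A\cup S$. Suppose that $u$ is an asymmetric solution near $A$ and that $P(u)$ vanishes to infinite order on $S$. Then, for every $\ell$, the structure $u$ is a limit in $C^\ell(K)$ of asymmetric solutions defined on neighbourhoods of $K$.
\end{prop}

The lemmas below will also be used in the \emph{flat situation}: $K=A$ is the closed unit ball of $\R^n$, $S$ is empty, $\lambda=0$ and $u$ is flat.

Write $A=\{p\leq0\}$, where $0$ is a regular value of $p$. For small $\delta\geq0$ put $N_\delta=\{p\leq\delta\}\cup\{|t|\leq\delta\}$, so that $N_0=K$. We work in a relatively compact open set $\Omega$ which contains a compact neighbourhood $K_1$ of all these sets. Pseudodifferential operators have kernels supported close to the diagonal, so that the sections constructed below are supported in a fixed compact subset of $\Omega$.

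Let $s>n+2$ be an integer and let $\|\cdot\|_s$ be the $H^s$ norm. Define the seminorms
\[
\|f\|_{s,\delta}=\inf\{\|\tilde f\|_s\colon \tilde f \text{ is supported in } K_1 \text{ and } \tilde f=f\text{ near }N_\delta\}.
\]
They decrease to $\|f\|_{s,0}$ as $\delta\to0$. Differential operators are bounded for them, uniformly in $\delta$.

Let $\chi_\delta$ be cut-off functions equal to $1$ near $K$, supported in $N_\delta$, with $\nabla^j\chi_\delta=O(\delta^{-j})$. If $a$ is smooth and vanishes to infinite order on $K$, then $\chi_\delta a\to0$ in $C^\infty$. By Lemma \ref{bianchi}, it follows that
\begin{equation}\label{flat}
\|P(u)\|_{s,0}=0,\qquad \|QP'h\|_{s-1,0}=0\quad\text{for all }h\in H^{s+m}.
\end{equation}
In what follows the constants do not depend on $\delta$.

\subsection{The linear problem.}

\begin{lema}\label{div}
Let $e\in H^{s-1}$ be a vector field supported in $K_1$ which vanishes near $N_\delta$. There is $T\in H^s$, vanishing near $N_\delta$, such that $\|T\|_s+\|QT-e\|_s\leq C\|e\|_{s-1}$.
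\end{lema}
\begin{proof}
With $\mu$ as in subsection \ref{skill}, we have $Q\mu^*=-2\dv$ on symmetric tensors. So it is enough to treat the divergence. In a chart this is $\partial_jT^{ij}$ plus terms of order zero.

By transversality, $K_1$ is covered by finitely many charts in each of which the complement of $N_\delta$ is empty, the whole chart, or one of the sets
\[
\{x_1>\delta\},\qquad\{|x_2|>\delta\},\qquad\{x_1>\delta,\ |x_2|>\delta\}.
\]
Split $e$ with a fixed partition of unity. In the last two cases split it further according to the sign of $x_2$. This does not increase its norm, because $e$ vanishes near $x_2=0$. Consider one piece, say with $x_2>0$.

The coordinate functions $\theta^i$ are linearly independent on every open subset of the unit sphere. So there are smooth functions $a_k$, supported in $\{\theta^1>0,\ \theta^2>0\}$, with $\int a_k\theta^i=\delta^i_k$. The kernel
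\[
E^{ij}_k(x)=a_k(x/|x|)\,\frac{x^ix^j}{|x|^{n+1}}
\]
is symmetric in $i,j$, and $\partial_jE^{ij}_k$ is $\delta^i_k$ times the Dirac mass at $0$. It is homogeneous of degree $1-n$ and smooth away from $0$, so convolution with it gains one derivative locally. By the choice of its support, $E^{ij}_k*e^k$ vanishes near $N_\delta$. Multiply this tensor by a fixed cut-off function of the chart which equals $1$ on the support of the piece, and add up the results. All the error terms are of order zero in the convolutions, so they are bounded in $H^s$.
\end{proof}

The absence of Killing fields is used only in the next lemma.

\begin{lema}\label{density}
If $f\in H^s$ and $\|Qf\|_{s-1,0}=0$, then $\inf_h\|f-P'h\|_{s,0}=0$, where $h$ ranges over the sections in $H^{s+m}$ supported in $K_1$.
\end{lema}
\begin{proof}
The functionals bounded by $\|\cdot\|_{s,0}$ are the distributions in $H^{-s}$ supported in $K$. Let $k$ be one of them with $P'^*k=0$. We will find $X\in H^{1-s}$, supported in $K$, with $k=Q^*X$. Then $\langle k,f\rangle=\langle X,Qf\rangle=0$, and the Hahn--Banach theorem gives the result.

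\emph{Reduction to a smooth section.} Apply a parametrix of $QQ^*$ to $Qk$. We get $X_0\in H^{1-s}$ such that $k'=k-Q^*X_0$ has $Qk'$ smooth. Off $K$ the field $X_0$ is smooth, and each of its derivatives is bounded by a negative power of the distance to $K$.

If $a$ vanishes to infinite order on $K$, then $(1-\chi_\delta)a\nabla^jX_0$ converges in $C^\infty$, and its limit as a distribution is $a\nabla^jX_0$. So this product is smooth. By Lemma \ref{bianchi}, $P'^*k'=-P'^*Q^*X_0$ is therefore smooth. Since $\Delta$ is elliptic, $k'$ is smooth.

On $\Omega\setminus K$ the field $Y=-X_0$ solves
\begin{equation}\label{gauge}
Q^*Y=k'.
\end{equation}
It suffices to extend it to a smooth solution on $\Omega$, because then $X=X_0+Y$ has the required properties.

\emph{Extension over $A$.} Let $U$ be an open neighbourhood of $A$ on which $u$ is a solution, asymmetric unless we are in the flat situation. On $U$ we have $QP'=0$, and so $P'^*k'=0$. The set of points of $U$ near which (\ref{gauge}) is solvable is open. It meets every component of $U$, since it contains $U\setminus K$.

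This set is also closed. On a small ball in analytic coordinates, solve $QQ^*Y_1=Qk'$. Then $k''=k'-Q^*Y_1$ satisfies $\Delta k''=0$, so it is analytic. A solution of $Q^*Y_2=k''$ near one point of the ball is analytic by ellipticity. The transport equation along the segments issuing from that point extends it analytically to the whole ball, where it is still a solution by the identity theorem.

Thus (\ref{gauge}) is locally solvable on $U$. Two local solutions differ by a Killing field. If $u$ is asymmetric, they patch to a solution on $U$, and this agrees with $-X_0$ off $K$.

In the flat situation, take $U=\Omega$ to be a ball. Local elements of $\ker Q^*$ are restrictions of global ones, so (\ref{gauge}) has a solution on $\Omega$ by simple connectivity. On the connected set $\Omega\setminus K$ it differs from $-X_0$ by such an element, which we subtract. This finishes the flat situation.

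\emph{Extension across $S$.} The set of points of $S$ near which $Y$ extends smoothly is open and contains $S\cap A$. Let $O\times(-\eps,\eps)$ be a product neighbourhood disjoint from $A$, where $O$ is a coordinate ball in $S$ which contains a point $x_0$ of this set. Solve the transport equation along the segments from $(x_0,t)$ to $(x,t)$, with the initial values given by $Y$. The result is smooth in $(x,t)$, and it equals $Y$ for $t\neq0$. So the set contains $O$, and it is closed. As $S$ is connected, $Y$ extends everywhere.
\end{proof}

Compactness now converts density into an estimate which is uniform in $\delta$.

\begin{lema}\label{estimate}
There are $C$ and $\delta_0>0$ such that, for $0\leq\delta\leq\delta_0$, every $f\in H^s$ admits an $h$ with
\[
\|h\|_{s+m}\leq C\|f\|_{s,\delta},\qquad \|f-P'h\|_{s,\delta}\leq\tfrac14\|f\|_{s,\delta}+C\|Qf\|_{s-1,\delta}.
\]
\end{lema}
\begin{proof}
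Let $G$ be a parametrix of $\Delta$. By Lemma \ref{bianchi}, the principal symbols of $G$ and $Q^*Q$ commute. Hence
\begin{equation}\label{homotopy}
\mathrm{Id}=P'V+WQ+R,\qquad V=P'^*G,\quad W=G(Q^*Q)^{m-1}Q^*,
\end{equation}
where $V$ has order $-m$, and $W$ and $R$ have order $-1$.

Suppose that $\|f\|_{s,\delta}<1$ and $\|Qf\|_{s-1,\delta}<q$; we may assume $q\leq C$. Choose $\tilde f$ and $e$, supported in $K_1$ and equal to $f$ and $Qf$ near $N_\delta$, with $\|\tilde f\|_s<1$ and $\|e\|_{s-1}<q$. Apply Lemma \ref{div} to $Q\tilde f-e$, and put $f_1=\tilde f-T$. Then $f_1=f$ near $N_\delta$, and $\|f_1\|_s+\|Qf_1-e\|_s\leq C$. By (\ref{homotopy}),
\[
f_1=P'Vf_1+We+f_2,\qquad f_2=W(Qf_1-e)+Rf_1 .
\]
We have $\|We\|_s\leq Cq$, and then (\ref{flat}) gives $\|Qf_2\|_{s-1,0}\leq Cq$. Moreover $\|f_2\|_{s+1}\leq C$, so $f_2$ lies in a compact set $\mathcal C\subset H^s$ which does not depend on $\delta$.

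For each $F\in\mathcal C$ there are $h_F$, $C_F$ and $\delta_F>0$ with
\[
\|F-P'h_F\|_{s,\delta_F}<\tfrac18+C_F\|QF\|_{s-1,0}.
\]
This follows from Lemma \ref{density} if the last seminorm vanishes; otherwise take $h_F=0$ and $C_F$ large. The inequality persists near $F$ with the same $h_F$, $C_F$ and $\delta_F$, so finitely many choices serve for all of $\mathcal C$. Let $\delta_0$ be the least of these $\delta_F$, and put $h=Vf_1+h_F$, using a choice which serves for $f_2$. Then $\|h\|_{s+m}\leq C$ and $\|f-P'h\|_{s,\delta}\leq\frac18+Cq$. The lemma follows by homogeneity.
\end{proof}

\subsection{The nonlinear problem.}

\begin{lema}\label{iteration}
There is $c>0$ with the following property. If $0\leq\delta\leq\delta_0$ and $\|w_0\|_{s+m}+\|P(u+\dd_\lambda w_0)\|_{s,\delta}<c$, then there is $w$ with
\[
P(u+\dd_\lambda w)=0\ \text{ on }N_\delta,\qquad \|w-w_0\|_{s+m}\leq C\|P(u+\dd_\lambda w_0)\|_{s,\delta}.
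\]
The statement remains true, with uniform constants, if $(\lambda,u)$ is replaced by any pair sufficiently close to it in the $C^\infty$ topology, subject to (\ref{pair}) in case {\rm(G)}.
\end{lema}
\begin{proof}
Put $u_j=u+\dd_\lambda w_j$ and $f_j=P(u_j)$. Let $h_j$ be given by Lemma \ref{estimate} for $f_j$, and put $w_{j+1}=w_j-h_j$. Suppose that $w_j$ and $w_{j+1}$ have norm at most $\eps$. The Bianchi identity gives $Qf_j=(Q-Q_{u_j})f_j$, so $\|Qf_j\|_{s-1,\delta}\leq C\eps\|f_j\|_{s,\delta}$. Also $\|f_{j+1}-f_j+P'h_j\|_s\leq C\eps\|h_j\|_{s+m}$. Therefore
\[
\|f_{j+1}\|_{s,\delta}\leq(\tfrac14+C\eps)\|f_j\|_{s,\delta}.
\]
Fix $\eps$ with $C\eps<\frac18$. If $c$ is small, induction shows that the $w_j$ stay in the ball of radius $\eps$ and converge geometrically. The limit has the stated properties. For a nearby pair $(\lambda,u)$ we keep the original operators $P'$ and $Q$. This adds only a small constant to the factor $\frac14+C\eps$.
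\end{proof}

\begin{proof}[Proof of Proposition \ref{merg}]
By (\ref{flat}), $\|P(u)\|_{s,\delta}\to0$ as $\delta\to0$. Lemma \ref{iteration} with $w_0=0$ gives, for small $\delta>0$, structures which are solutions on $N_\delta$. They converge to $u$ in $C^k$, where $k$ is as large as we wish if $s$ is large.

Each of these solutions is analytic in the atlas of its harmonic coordinates on the interior of $N_\delta$, and this atlas is $C^k$-compatible with the given one \cite{DK}. Near $K$, approximate the identity in $C^k$ by a map which is smooth from the given atlas to the harmonic one. The pullback is a smooth solution near $K$, close to $u$ in $C^{k-1}(K)$. Finally, $K$ has finitely many components and each meets $A$. So, by subsection \ref{skill}, the new solution is asymmetric near $K$ if $k$ is large and the approximation is good enough.
\end{proof}

\section{Extension of solutions}\label{sext}

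We need one asymmetric solution to start from.

\begin{lema}\label{germ}
There is an asymmetric solution near $0\in\R^n$ which equals the standard structure at $0$, and whose Weyl operator at $0$ has rank at least $\dim\g$.
\end{lema}
\begin{proof}
Consider pairs of complex covectors $\xi,a$ which span a totally isotropic plane and satisfy $b=\xi\wedge a\in\g\otimes\C$. They exist: $\g$ contains the algebra $\mathfrak{su}(2)$ of some $\C^2\subset\R^n$, and we can take $b=dz_1\wedge d\bar z_2$.

The linearized curvature of $h=e^{\xi\cdot x}a\otimes a$ is a non-zero constant times $e^{\xi\cdot x}\,b\otimes b$, whose Ricci contraction vanishes. In case (G), $h$ is induced by the variations $\frac12e^{\xi\cdot x}a\wedge i(a)\chi$ of $\chi=\varphi_0$ and $\chi=*\varphi_0$. These are closed. Indeed, $b$ annihilates $\chi$, which means that $\xi\wedge i(a)\chi=a\wedge i(\xi)\chi$, and so $a\wedge\xi\wedge i(a)\chi=0$. Hence the variations are exact. In both cases $h$ comes from a complex element of $\ker P'$ at the flat structure.

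The group $\mathrm O(n)$, or $\Gt$, acts irreducibly on $\C^n$ and on $\g\otimes\C$. So there are finitely many pairs $(\xi_j,a_j)$ such that the $\xi_j$ span $\C^n$ and the $b_j$ span $\g\otimes\C$. After scaling, all the $\xi_j$ and $\bar\xi_j$ are distinct. We obtain a real $w_1\in\ker P'$ with linearized curvature
\[
R'=\sum_j\re\big(c_je^{\xi_j\cdot x}\,b_j\otimes b_j\big).
\]
The determinant of $R'(0)$ on $\g$ is a non-zero polynomial in the $c_j$ and $\bar c_j$, because the $b_j$ contain a basis. We choose all $c_j\neq0$ so that it does not vanish.

No Euclidean Killing field $Y=Bx+y\neq0$ satisfies $\Lie_YR'=0$. Indeed, the coefficient of $e^{\xi_j\cdot x}$ in $\Lie_YR'$ is an affine function of $x$. Its linear part gives $\xi_j\cdot Bx=0$ for all $j$, so $B=0$. Its constant part then gives $\xi_j\cdot y=0$, so $y=0$. By analyticity, $Y$ is determined by a finite jet of $\Lie_YR'$ at $0$.

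Cut off $w_1$ outside the unit ball. Apply Lemma \ref{iteration} in the flat situation, with $s$ large, $\delta=0$, $w_0=\tau w_1$ and the parameter $\tau^2\lambda$ in place of $\lambda$. In case (G) use the pair $(\varphi_0+\tau^2\lambda\beta_0,*\varphi_0)$, where $d\beta_0=*\varphi_0$. The initial error is $O(\tau^2)$. So we get solutions on the unit ball whose curvature is $\tau R'+O(\tau^2)$, together with as many derivatives as we wish.

For small $\tau\neq0$, the Weyl operator at $0$ has rank at least $\dim\g$. Dividing the equations $(\Lie_Y\nabla^j\Rm)(0)=0$ by $\tau$ shows that the solution is asymmetric. Finally, scale it so that the constant becomes $\lambda$, pass to harmonic coordinates, and make a linear change of variables.
\end{proof}

In normal coordinates based on an adapted frame, any structure is close to the standard one on a small ball, and so is the solution of Lemma \ref{germ}. Using a cut-off function, we can therefore make a structure equal to this solution near any sufficiently small closed ball. The change is $C^0$-small and is supported arbitrarily near the ball. We call this \emph{inserting the model}.

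In case (G) we also need the relative form of the holonomic approximation theorem \cite[Section 3.1]{EM}. Let $S$ be a closed hypersurface, and let $\mathcal J$ be a section of the $1$-jet bundle of a vector bundle, holonomic near a compact set $K$. Then there are an arbitrarily $C^0$-small compactly supported isotopy $F_\tau$, fixed near $K$, and a section defined near $K\cup F_1(S)$, whose $1$-jet is arbitrarily close to $\mathcal J$ and equals $\mathcal J$ near $K$.

\begin{prop}\label{ext}
Let $u$ be a structure on $M$ which is an asymmetric solution near a compact set $K$. Let $S$ be a closed connected two-sided hypersurface, and let $\eps>0$ and $\ell\geq0$. There are a compactly supported isotopy $F_\tau$, fixed near $K$ and $\eps$-small in $C^0$, and a structure $u'$ on $M$ such that:
\begin{enumerate}
\item[1.] $u'$ is an asymmetric solution near $K\cup F_1(S)$.
\item[2.] $|u'-u|<\eps$ on $M$, and $u'=u$ outside a compact set.
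\item[3.] $\|u'-u\|_{C^\ell(K)}<\eps$.
\end{enumerate}
In case {\rm(E)} the isotopy can be taken constant.
\end{prop}
\begin{proof}
We may assume that $K\neq M$. If $S$ misses $K$, insert the model at a point of $S$ and add that point to $K$.

In case (G), regard $\Lambda^4$ as a summand of $T^*M\otimes\Lambda^3$, by means of a right inverse of the wedge product. Put $\mathcal J=j^1\varphi+(\lambda*\varphi-d\varphi)$. This jet has value $\varphi$ and exterior derivative $\lambda*\varphi$, and it is holonomic near $K$. Holonomic approximation and a cut-off give a $C^0$-small change of $\varphi$, supported away from $K$, after which $P(u)=\lambda^{-1}d\varphi-*\varphi$ is arbitrarily small along $F_1(S)$. Rename this hypersurface $S$.

Choose a compact domain $A\supset K$, with $A\neq M$, near which $u$ is an asymmetric solution. By Sard's theorem we can take $\partial A$ transverse to $S$. Apply Proposition \ref{formal} and then Proposition \ref{merg}. Finally, join the resulting solution to the structure given by Proposition \ref{formal}, using a cut-off function in a small neighbourhood of $A\cup S$.
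\end{proof}

\section{Existence theorems}\label{main}

\subsection{Open manifolds.}

\begin{proof}[Proof of Theorems \ref{einstein} and \ref{killing}]
An open manifold has a proper Morse function, bounded below, with no critical point of index $n$ \cite{Ph}. We may suppose that its critical values are distinct. Exhaust $M$ by regular sublevel sets $A_1\subset A_2\subset\cdots$, with at most one critical point between consecutive levels, where $A_1$ is a small ball around the minimum $x_0$.

Let $D_j$ be the core of the handle attached to $A_j$. It is a disc of dimension at most $n-1$, or is empty. Given any neighbourhood of $A_j\cup D_j$, there is a compactly supported isotopy, fixed near $A_j$, which carries $A_{j+1}$ into it. Moreover, $D_j$ is a standard disc of positive codimension in some chart, so it lies on an embedded sphere $S_j$ of dimension $n-1$.

Start from any structure and insert the model at $x_0$. Taking $A_1$ small enough, we get a structure $u_1$ which is an asymmetric solution near $A_1$. Suppose that $u_j$ is an asymmetric solution near $A_j$. Apply Proposition \ref{ext} to $A_j$ and $S_j$. Then $F_1^*u'$ is an asymmetric solution near $A_j\cup D_j$. Pulling it back by an isotopy as above, we get a structure $u_{j+1}$ which is an asymmetric solution near $A_{j+1}$. Both isotopies are fixed near $A_j$, so
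\[
\|u_{j+1}-u_j\|_{C^{\ell_j}(A_j)}<\eps_j,
\]
where $\ell_j\to\infty$ and $\eps_j>0$ are at our disposal.

If the $\eps_j$ decrease fast enough, the $u_j$ converge smoothly on compact sets to a structure $u$, which is a solution on $M$. Any given finite jet of $u$ at $x_0$ can be kept close to that of the model. So $u$ is asymmetric, and its Weyl operator has rank at least $\dim\g$ near $x_0$. In case (E) with $\lambda=0$, the holonomy algebra contains the image of this operator, and it is therefore $\mathfrak{so}(n)$. This proves Theorem \ref{einstein}.

In case (G), take $\lambda=4$. The structure $u_j$ is joined to $u_{j+1}$ by the segment from $u_j$ to $u'$, followed by the two isotopies. On $A_j$ this path stays within $\eps_j$ of $u_j$. Hence the concatenation of all these paths extends to a homotopy which ends at $u$.

The cone has the closed $\Sp$ form $r^3dr\wedge\varphi+r^4*\varphi=\frac14d(r^4\varphi)$. Its curvature is the Weyl tensor of $M$, extended by zero in the radial direction. The image of the curvature lies in the stabilizer $\g_2\subset\mathfrak{spin}(7)$ of $\partial_r$, and over a neighbourhood of $x_0$ it has dimension $14$. So the holonomy algebra contains this stabilizer. If they were equal, $\partial_r$ would be parallel on an open set, which is false. Since $\g_2$ is maximal in $\mathfrak{spin}(7)$, the holonomy is $\Sp$. Finally, the real spinor bundle of a spin $7$-manifold has rank $8$, so it has a unit section, and there is a $\Gt$ structure to start from.
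\end{proof}

\subsection{Closed manifolds.}

\begin{proof}[Proof of Theorem \ref{dense}]
Let $u_0$ be the given structure, which we use to measure norms, distances and volumes. We may assume that $\eps$ is small. Put $K_0=\emptyset$. We construct structures $u_j$ and compact sets $K_j$, with $K_{j-1}$ in the interior of $K_j$, such that:
\begin{enumerate}
\item[1.] $u_j$ is an asymmetric solution near $K_j$.
\item[2.] $u_j-u_{j-1}$ has norm less than $2^{-j-1}\eps$ in $C^0(M)$ and in $C^j(K_{j-1})$.
\item[3.] $M\setminus K_j$ has volume less than $1/j$, and its components have diameter less than $1/j$.
\end{enumerate}

By Vitali's theorem, there are finitely many disjoint, arbitrarily small closed balls in $M\setminus K_{j-1}$ which cover it up to a set of volume less than $1/j$. Insert the model in each of them, and add the balls to the compact set.

Next cover $M$ by finitely many open geodesic balls $B_i$ of diameter less than $1/(2j)$, with smooth boundary. Apply Proposition \ref{ext} successively to the spheres $\partial B_i$, each time adding the displaced sphere to the compact set. If the displacements are small, the displaced balls still cover $M$ and have diameter less than $1/j$. A connected set which misses all their boundaries lies in one of them. Let $u_j$ be the resulting structure, and let $K_j$ be a small compact neighbourhood of the resulting compact set.

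The $u_j$ converge uniformly to a continuous structure within $\eps$ of $u_0$. On the open set $\bigcup K_j$ the convergence is locally smooth, so the limit is a solution there. By the third property, the complement $Z$ has measure zero and its components are points.
\end{proof}

\subsection{Consequences and examples.}
Attaching an open collar and applying Theorem \ref{einstein}, we see that the moduli spaces studied in \cite{AH,An} are never empty when $n\geq4$.

\begin{coro}
Every compact manifold of dimension $n\geq4$ with non-empty boundary has, for each $\lambda\in\R$, a metric with $\Ric=\lambda g$ which is smooth up to the boundary.
\end{coro}

Theorem \ref{killing} gives structures in the two neighbouring dimensions.

\begin{coro}
The following hold.
\begin{enumerate}
\item[1.] If $M$ is an open spin $7$-manifold, then $M\times S^1$ has a locally conformally parallel $\Sp$ structure whose Lee form is not exact, and whose local parallel structures have holonomy $\Sp$.
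\item[2.] Every $\SU(3)$ structure on a $6$-manifold $N$, closed or not, is homotopic to a nearly half-flat one, that is, to one with $d\rho=2\omega^2$.
\end{enumerate}
\end{coro}
\begin{proof}
For the first claim, the form $\Omega=dt\wedge\varphi+*\varphi$ satisfies $d\Omega=-4\,dt\wedge\Omega$. It is locally conformal to the cone, whose local holonomy is $\Sp$ everywhere by analyticity. For the second, apply Theorem \ref{killing} to the product $\Gt$ structure on $N\times\R$, and restrict the homotopy to $N\times\{0\}$.
\end{proof}

\subsection*{An example in dimension four.}
Let $M$ be the connected sum of $k\geq5$ copies of $\C\mathbb P^2$. Its Euler characteristic is $k+2$ and its signature is $k$, so the Hitchin--Thorpe inequality excludes smooth Einstein metrics. The complement of a point is simply connected and not spin, so it has neither a metric of constant curvature nor a hyperk\"ahler metric. By Theorem \ref{einstein} it has Einstein metrics with positive, zero and negative constant. By Theorem \ref{dense}, every metric on $M$ is a uniform limit of continuous metrics which are smooth and Ricci-flat off a totally disconnected null set, and this set cannot be empty.

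\begin{thebibliography}{99}
\bibitem{ACFH} I. Agricola, S. Chiossi, T. Friedrich and J. H\"oll, \emph{Spinorial description of $\SU(3)$- and $\Gt$-manifolds}, J. Geom. Phys. 98 (2015).
\bibitem{AH} Z. An and L.-H. Huang, \emph{Local structure theory of Einstein manifolds with boundary}, arXiv:2405.17577.
\bibitem{An} M. T. Anderson, \emph{On boundary value problems for Einstein metrics}, Geom. Topol. 12 (2008).
\bibitem{AS} G. Antonelli and G. Sz\'ekelyhidi, \emph{Removability of non-isolated singularities for Einstein metrics and RCD spaces}, arXiv:2609.01464.
\bibitem{Ba} C. B\"ar, \emph{Real Killing spinors and holonomy}, Comm. Math. Phys. 154 (1993).
\bibitem{Be} A. L. Besse, \emph{Einstein manifolds}, Springer, 1987.
\bibitem{Br87} R. L. Bryant, \emph{Metrics with exceptional holonomy}, Ann. of Math. 126 (1987).
\bibitem{Br10} R. L. Bryant, \emph{Non-embedding and non-extension results in special holonomy}, in The many facets of geometry, Oxford Univ. Press, 2010.
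\bibitem{BS} R. L. Bryant and S. Salamon, \emph{On the construction of some complete metrics with exceptional holonomy}, Duke Math. J. 58 (1989).
\bibitem{CD} P. T. Chru\'sciel and E. Delay, \emph{On mapping properties of the general relativistic constraints operator in weighted function spaces, with applications}, M\'em. Soc. Math. Fr. 94 (2003).
\bibitem{CLSS} V. Cort\'es, T. Leistner, L. Sch\"afer and F. Schulte-Hengesbach, \emph{Half-flat structures and special holonomy}, Proc. London Math. Soc. 102 (2011).
\bibitem{CS} J. Corvino and R. Schoen, \emph{On the asymptotics for the vacuum Einstein constraint equations}, J. Differential Geom. 73 (2006).
\bibitem{CM} M. Costabel and A. McIntosh, \emph{On Bogovski\u{\i} and regularized Poincar\'e integral operators for de Rham complexes on Lipschitz domains}, Math. Z. 265 (2010).
\bibitem{CN} D. Crowley and J. Nordstr\"om, \emph{New invariants of $\Gt$-structures}, Geom. Topol. 19 (2015).
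\bibitem{CR} S. Czimek and I. Rodnianski, \emph{Obstruction-free gluing for the Einstein equations}, arXiv preprint, 2022.
\bibitem{DK} D. DeTurck and J. Kazdan, \emph{Some regularity theorems in Riemannian geometry}, Ann. Sci. \'Ecole Norm. Sup. 14 (1981).
\bibitem{EM} Y. Eliashberg and N. Mishachev, \emph{Introduction to the $h$-principle}, Amer. Math. Soc., 2002.
\bibitem{FMM} A. Fischer, J. Marsden and V. Moncrief, \emph{The structure of the space of solutions of Einstein's equations I: one Killing field}, Ann. Inst. H. Poincar\'e A 33 (1980).
\bibitem{Fo} F. Forstneri\v c, \emph{Noncritical holomorphic functions on Stein manifolds}, Acta Math. 191 (2003).
\bibitem{FKMS} T. Friedrich, I. Kath, A. Moroianu and U. Semmelmann, \emph{On nearly parallel $\Gt$-structures}, J. Geom. Phys. 23 (1997).
\bibitem{Gr} M. Gromov, \emph{Partial differential relations}, Springer, 1986.
\bibitem{Hir} M. W. Hirsch, \emph{On imbedding differentiable manifolds in Euclidean space}, Ann. of Math. 73 (1961).
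\bibitem{Hit} N. Hitchin, \emph{Stable forms and special metrics}, Contemp. Math. 288 (2001).
\bibitem{Jo} D. Joyce, \emph{Compact manifolds with special holonomy}, Oxford Univ. Press, 2000.
\bibitem{Lo} J. Lohkamp, \emph{Curvature $h$-principles}, Ann. of Math. 142 (1995).
\bibitem{MOT} Y. Mao, S.-J. Oh and Z. Tao, \emph{Initial data gluing in the asymptotically flat regime via solution operators with prescribed support properties}, arXiv:2308.13031.
\bibitem{MT} Y. Mao and Z. Tao, \emph{Localized initial data for Einstein equations}, arXiv preprint, 2022.
\bibitem{MM} L. Mart\'in-Merch\'an, \emph{Spinorial classification of $\Sp$ structures}, arXiv preprint, 2018.
\bibitem{No} K. Nomizu, \emph{On local and global existence of Killing vector fields}, Ann. of Math. 72 (1960).
\bibitem{Ph} A. Phillips, \emph{Submersions of open manifolds}, Topology 6 (1967).
\end{thebibliography}

\end{document}
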